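\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\HH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\be}{\mathbf e}
\newcommand{\br}{\mathbf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\convd}{\stackrel{\mathrm d}{\longrightarrow}}

\title[Fluctuations of first-passage percolation on quadrangulations]{Gaussian fluctuations for first-passage percolation on random quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a central limit theorem for first-passage percolation on the uniform quadrangulation with $n$ faces, for independent edge weights bounded away from zero and infinity. To first order, the weighted distance is known to be a constant multiple of the graph distance, which has order $n^{1/4}$. We show that the difference has order $n^{1/8}$ and is asymptotically Gaussian, unless the weights are deterministic. For distances from a uniform vertex, the difference converges in the sense of random finite-dimensional distributions to a Brownian motion indexed by the tree of geodesics of the Brownian sphere. This is the head of a second Brownian snake, driven by the one which encodes the map. We also obtain a bound with the optimal exponent for all pairs of vertices simultaneously. The main step is to prove that optimal paths are pinned to graph geodesics.
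\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Q_n$ be a uniformly random rooted quadrangulation of the sphere with $n$ faces, and let $d$ be its graph distance. We give the edges independent weights with a common law $\nu$, and write $d_\omega(u,v)$ for the least total weight of a path from $u$ to $v$. Throughout, the support of $\nu$ has minimum $a>0$ and maximum $b<\infty$. Distances in $Q_n$ are of order $n^{1/4}$, and on this scale the weights only change the unit of length. Indeed Leh\'ericy \cite{Leh}, extending work of Curien and Le Gall \cite{CLG} on triangulations, proved that $\max|d_\omega-cd|=o(n^{1/4})$ in probability, for a constant $c$. In this paper we find the size and the law of the error.

Our starting point is a result on trees. Addario-Berry, Donderwinkel, Goldschmidt and Mitchell \cite{ADGM} compare heights in a size-conditioned Bienaym\'e tree with heights in its looptree. The two are proportional to first order. Their difference is a globally centered discrete snake, and so it converges on rescaling to the Brownian snake. In a tree, the difference is a sum along an ancestral line by definition. In a map, two metrics have different geodesics, and no such sum is given in advance. We show that the conclusion nevertheless holds, with the tree of graph geodesics in place of the genealogical tree.

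\subsection{Main result}

\begin{thm}\label{thm:main}
There are constants $c\in[a,b]$ and $\sigma\ge0$, depending only on $\nu$, such that the following hold. Moreover, $\sigma>0$ unless $\nu$ is a point mass.
\begin{enumerate}
\item[(i)] If $u_n,v_n$ are independent uniform vertices of $Q_n$, then as $n\to\infty$,
\[
\frac{d_\omega(u_n,v_n)-c\,d(u_n,v_n)}{\sqrt{d(u_n,v_n)}}\convd N(0,\sigma^2).
\]
\item[(ii)] For all $\eps,A>0$, with probability $1-O(n^{-A})$, all vertices $u,v$ of $Q_n$ satisfy
\[
|d_\omega(u,v)-c\,d(u,v)|\le n^{\eps}\sqrt{d(u,v)}.
\]
\end{enumerate}
\end{thm}

In particular, for non-constant weights, $\max|d_\omega-cd|=n^{1/8+o(1)}$ in probability.

We next describe the joint law of the errors. Choose a uniform vertex $v_*$, and encode $(Q_n,v_*)$ by a labelled tree with $n$ edges, as recalled in Section~\ref{sec:enc}. For $t\in[0,1]$, let $x_n(t)$ be the vertex visited at time $\lfloor 2nt\rfloor$ of the contour, and let $C_n(t)$ and $R_n(t)$ be its height and label. Put $\lambda_n=(8n/9)^{1/4}$. By \cite{CS,LG13,Mie13},
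\begin{equation}\label{eq:sphere}
\Big(\frac{C_n(\cdot)}{\sqrt{2n}},\ \frac{R_n(\cdot)}{\lambda_n},\ \frac{d(x_n(\cdot),x_n(\cdot))}{\lambda_n}\Big)\convd(\be,\br,\mathbf d)
\end{equation}
uniformly. Here $(\be,\br)$ is the head of the Brownian snake driven by a normalised excursion. The pseudo-metric $\mathbf d$ defines the Brownian sphere, and is a measurable function of $(\be,\br)$. For $s\le t$ set
\[
\br^*(s,t)=\max\Big(\min_{[s,t]}\br,\ \min_{[0,s]\cup[t,1]}\br\Big)-\min_{[0,1]}\br .
\]
This is the length shared by the geodesics from $s$ and from $t$ to the distinguished point. Given $(\be,\br)$, let $\br^{(2)}$ be the centered Gaussian process with covariance $\br^*$. It is the head of a Brownian snake whose lifetime process is $\br$, re-rooted at its minimum. Finally, write
\[
X_n(w)=d_\omega(w,v_*)-c\,d(w,v_*).
\]

\begin{thm}\label{thm:snake}
Let $U_1,U_2,\dots$ be independent uniform variables on $[0,1]$, independent of everything else. For each $k\ge1$, jointly with $(U_i)_{i\le k}$ and with \eqref{eq:sphere},
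\[
\Big(\lambda_n^{-1/2}X_n(x_n(U_i))\Big)_{i\le k}\convd\big(\sigma\,\br^{(2)}_{U_i}\big)_{i\le k}.
\]
\end{thm}

We do not treat unbounded weights, or the joint law of the errors from several sources. The numerical exponents in the proofs have not been optimised.

\subsection{Related work}

The first-order results of \cite{CLG,Leh} were extended to simple triangulations and their duals in \cite{AFL,Stu}, with applications to cubic planar graphs. These papers bound the error by $o(n^{1/4})$. We know of no earlier polynomial bound, and of no earlier limit law. Exponential weights on dual maps admit exact computations of a different kind; see \cite{AB,Kam}. Up to normalisation, $\br^{(2)}$ is the second of the iterated Brownian snakes of Lionni and Marckert \cite{LM}.

The behaviour we find differs from that predicted on $\mathbb Z^2$, where passage times over distance $h$ should have non-Gaussian fluctuations of order $h^{1/3}$; see \cite{ADH}. In a random map, optimal paths have little room to wander: in a half-plane model, they remain at a tight distance from the graph geodesic (Theorem~\ref{thm:half}).

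Several of our tools have precedents. Subadditivity across the layers of a half-plane is the method of \cite{CLG}, where the layers come from Krikun's decomposition \cite{Kri}; we read them directly from labelled trees. The view of a quadrangulation from a point on a geodesic appears in \cite{Dieu}. Bounding all balls by re-rooting is an idea of Le Gall \cite{LG07,LG10}. Our block arguments for lower deviations are in the spirit of Kesten \cite{Kes}. The passage from approximate additivity to a central limit theorem goes back to Jain and Orey \cite{JO}, and our lower bound on the variance uses an inequality as in \cite{NP}.

\subsection{Overview of the proofs}

Cutting a labelled tree where the labels first reach $-1,-2,\dots$ divides the quadrangulation into layers. In a half-plane model the layers are independent and identically distributed. The numbers of vertices on successive cuts evolve as a critical branching process, in which a family survives $r$ generations with probability of order $r^{-2}$. The key fact is that these probabilities are summable. A path which descends at a steady rate can only move sideways slowly. It is therefore confined to an \emph{envelope} which evolves as a branching process with immigration, and summability keeps this envelope thin (Section~\ref{sec:short}).

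Concentration of passage times forces optimal paths to descend steadily, and so pins them to a graph geodesic. Conversely, pinning turns the passage time into a sum of independent blocks, and so improves the concentration. In Section~\ref{sec:conc} we iterate this loop, starting from the law of large numbers and ending with the exponent $1/2$. To obtain strong enough probability bounds we must control paths started anywhere. For this we show that every steadily descending path joins one of a few geodesics. Section~\ref{sec:half} gives the central limit theorem in the half-plane. In Section~\ref{sec:finite} we pass to $Q_n$, by showing that the envelope of a geodesic is asymptotically independent of the rest of the map.

\subsection{Asymptotic notation}

An event holds \emph{with overwhelming probability in $N$} (w.o.p.) if it fails with probability $O(N^{-A})$ for every $A$, uniformly in any other scales present. We write $\Lambda=N^\eps$, where $\eps>0$ is fixed and as small as required, and we take $N$ large. The letter $C$ denotes a constant which may change from line to line. We omit integer parts. Scales used as grid spacings are rounded to powers of two, so that smaller ones divide larger ones; this affects only constants. ``With high probability'' means with probability tending to one, and $o(\cdot)$ bounds on random quantities hold in probability.

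\section{Trees, quadrangulations, and their encodings}\label{sec:enc}

\subsection{Labelled trees}

Under $\bP$, let $\tau$ be a Bienaym\'e tree with offspring law $(2^{-j-1})_{j\ge0}$. The root has label $0$, and the label increments along edges are independent and uniform on $\{-1,0,1\}$. The \emph{level} of a vertex is minus its label; we picture levels as increasing downwards. Each corner carries an independent weight of law $\nu$. The \emph{size} of $\tau$ is its number of edges, and $\bP_n$ is $\bP$ conditioned on size $n$.

The \emph{successor} of a corner at level $j$ is the next corner at level $j+1$, in cyclic contour order. Corners of maximal level have an extra vertex $v_*$ as successor. Join every corner to its successor by an edge, which inherits the weight of the corner. Under $\bP_n$ the result is the weighted pointed quadrangulation $(Q_n,v_*)$; see \cite{CS,LG13}. Each edge changes the level by one, and iterating the successor gives a graph geodesic to $v_*$. Given the map, $v_*$ is uniform. The law $\bP_n$ is invariant under re-rooting at a uniform corner, which does not change the pointed map.

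A tree is \emph{$r$-deep} if it has a vertex $r$ levels below its root. By \cite{BDG}, this has probability
\begin{equation}\label{eq:p}
p_r=\frac{2}{(r+1)(r+2)} .
\end{equation}
Since the offspring law is critical, the expected number of vertices whose ancestral labels satisfy a given stopping rule is the corresponding probability for the lazy simple random walk. We use this fact freely.

\subsection{The half-plane and its lines}

Let $(\tau_i)_{i\in\mathbb Z}$ be independent copies of $\tau$, with roots at level $0$. Here a root with $j$ children has $j+1$ corners. Concatenate the contours, and join each corner to its successor. We call the resulting weighted graph $\HH$, and write $o$ for the root of $\tau_0$.

For $k\ge0$, the \emph{line} $L_k$ consists of the vertices at level $k$ whose strict ancestors all have smaller level. We index $L_k$ by $\mathbb Z$ in contour order, giving index $0$ to its first vertex in $\bigcup_{i\ge0}\tau_i$, and we identify vertices of $L_k$ with their indices. Each root has on average one descendant on $L_k$. Let $\HH_k$ be the subgraph spanned by the subtrees rooted on $L_k$. Let $\cF_k$ be generated by the forest in which these subtrees, with their weights, are reduced to their roots.

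For $u\in L_k$, let $\gamma_u$ be the path of successors from the first corner of $u$. It meets $L_l$ at a vertex $\gamma_u(l)$, namely the first one which descends from $u$ or from a vertex to the right of $u$. We write $\gamma=\gamma_o$, so that $\gamma(l)$ has index $0$. For $i<i'$ on $L_k$,
\begin{equation}\label{eq:merge}
\text{$\gamma_i$ and $\gamma_{i'}$ meet within $r$ steps if none of the trees $i,\dots,i'-1$ is $r$-deep.}
\end{equation}
Also, $i$ and $i+1$ are at distance at most $2$, since the last corner of $i$ and the first corner of $i+1$ have the same successor.

\begin{lem}\label{lem:lines}
\textup{(i)} The graph $\HH_k$ is a copy of $\HH$, independent of $\cF_k$. The edges outside $\HH_k$ are determined by $\cF_k$, and meet $\HH_k$ only on $L_k$.

\textup{(ii)} An edge joining the tree of $i\in L_k$ to another tree of $\HH_k$ has an endpoint on $\gamma_i\cup\gamma_{i+1}$. An edge of $\HH_k$ at levels at most $k+r$ does not pass over an entire $r$-deep tree.
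\end{lem}

\begin{proof}
Independence is the branching property at $L_k$. Levels change by at most one along the contour. So a corner of $\HH_k$ at level less than $k$ has its successor in the same tree, and any other corner of $\HH_k$ has its successor below $L_k$. A corner outside $\HH_k$ has level less than $k$, so its successor comes no later than the next corner of $L_k$. This proves (i).

An edge entering the tree of $i$ from the left ends at the first corner of some level in that tree, which lies on $\gamma_i$. An edge leaving it to the right ends at the first corner of some level after that tree, which lies on $\gamma_{i+1}$. The last claim is immediate from the definition of the successor.
\end{proof}

For $v\in L_j$, let $T_k(v)$ be the least weight of a path in $\HH_j$ from $v$ to $L_{j+k}$. It is $\cF_{j+k}$-measurable and lies in $[ak,bk]$. If $v$ is $\cF_j$-measurable, then $T_k(v)$ is independent of $\cF_j$ and is distributed as $T_k:=T_k(o)$. Restarting at the endpoints of optimal paths shows that
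\begin{equation}\label{eq:sub}
T_{k_1+\dots+k_j}\le T'_{k_1}+\dots+T'_{k_j},
\end{equation}
where the terms on the right are independent and $T'_k$ has the law of $T_k$. Hence $\bE T_h/h$ converges to its infimum, which we take as the definition of $c$. By \eqref{eq:sub} and the law of large numbers, $(T_h/h-c)_+\to0$ in probability. Since $T_h/h$ is bounded and has mean at least $c$, it follows that $T_h/h\to c$ in probability.

Let $\pi$ be a path in $\HH_j$ from $L_j$ to $L_k$. For $j\le l\le k$ let $v_l$ be its \emph{last} visit to $L_l$. Write $\pi[l,l']$ for the portion from $v_l$ to $v_{l'}$, and $\omega(\cdot)$ for total weight. By Lemma~\ref{lem:lines}(i), $\pi[l,l']$ lies in $\HH_l$, and therefore
\begin{equation}\label{eq:last}
\omega(\pi[l,l'])\ge T_{l'-l}(v_l).
\end{equation}
A vertex $v\in L_l$ is \emph{$r$-pinned to $\gamma_u$} if a path in $\HH_l$ with at most $r$ edges joins it to $\gamma_u(l)$. In this case $|T_k(v)-T_k(\gamma_u(l))|\le br$ for all $k$. When $\gamma_u=\gamma$ we simply say $r$-pinned.

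The same definitions apply to the finite map coded by $\tau$. There $L_k$ is a cyclically ordered set of $Z_k$ vertices, and we regard $\{v_*\}$ as the line following the last non-empty one.

\section{Short paths and envelopes}\label{sec:short}

\subsection{Horizontal displacement}

The estimates in this subsection hold uniformly in the scale, which will be essential at the start of the iteration. We prove the following volume bound in the appendix.

\begin{lem}\label{lem:volume}
Fix $C$. Let $r\ge1$ and $W\le N^Cr^2$. W.o.p., in the subgraph of $\HH$ spanned by $W$ given consecutive trees, every set of diameter at most $r$ has at most $\Lambda r^4$ vertices.
\end{lem}

Write $B(v,r)$ for the ball in the graph distance of $\HH$.

\begin{lem}\label{lem:short}
Fix $C$ and let $h\ge1$. Consider at most $N^C$ levels $k\le h$, and at most $N^C$ integers $r\in[h/N^C,Nh]$. For $v\in L_k$ there is an $\cF_k$-measurable union $U(v,r)$ of at most $\Lambda$ intervals of $L_k$, each of length $r^2$, with the following property. W.o.p., $B(o,Nh)$ lies in the trees $\tau_i$ with $|i|\le N^5h^2$, and for all such $k,r$ and all $v\in L_k\cap B(o,Nh)$:
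\begin{enumerate}
\item[(i)] every $v'\in L_k$ with $|v'-v|\le r^2$ is joined to $v$ in $\HH_k$ by at most $\Lambda r$ edges;
\item[(ii)] every path in $\HH_k$ from $v$ with at most $r$ edges stays in the trees at index distance less than $\Lambda r^2$ from $v$;
\item[(iii)] $B(v,r)\cap L_k\subset U(v,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Lambda_0=\Lambda^{1/100}$. Call a tree \emph{fat} if it has at least $r^4$ vertices and all its levels are within $C'r$ of the level of its root. By \eqref{eq:p} and \eqref{eq:q}, for a large constant $C'$ this has probability at least $1/(Cr^2)$. A fat tree has diameter $O(r)$ in the map, because the successor paths from all its corners meet $C'r+1$ levels below its root.

Divide a line into \emph{windows} of $\Lambda_0r^2$ vertices. By binomial tail bounds, w.o.p.\ a given window contains a fat tree, and contains between $1$ and $10\Lambda_0$ trees which are $r$-deep. By \eqref{eq:merge}, the window then has diameter at most $C\Lambda_0r$. If a set of diameter $O(r)$ meets $j$ such windows, their fat trees form a set of at least $jr^4$ vertices and of diameter at most $C\Lambda_0r$. Lemma~\ref{lem:volume}, used with $\Lambda_0$, then gives
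\begin{equation}\label{eq:windows}
j\le C\Lambda_0^5,
\end{equation}
provided all the paths involved lie in the trees to which that lemma is applied.

Suppose that a path from $o$ with at most $r$ edges leaves the trees with $|i|\le\Lambda_0^7r^2$, and stop it just before it does so. By Lemma~\ref{lem:lines}(ii), it visits every $r$-deep tree in this range on one side of $o$, and it passes within distance $r$ of the root of that tree or of the next root. This produces a set of diameter $O(r)$ meeting at least $\Lambda_0^6/4$ windows. All the paths involved end before the first $(C'r+1)$-deep tree to the right of the range, so w.o.p.\ they lie in the trees with $|i|\le2\Lambda_0^7r^2$. This contradicts \eqref{eq:windows}, and proves (ii) for $v=o$ with $\Lambda_0^7$ in place of $\Lambda$.

In particular, w.o.p.\ $B(o,N^2h)$ lies in the trees with $|i|\le N^5h^2$. These have on average at most $3N^5h^2$ vertices on $L_k$. The expected number of windows meeting or near them is thus polynomial in $N$. By Lemma~\ref{lem:lines}(i), the preceding statements hold w.o.p.\ for all these windows at once. This gives (i). It also gives (ii), with the bound $C\Lambda_0^9r^2$, by first moving from $v$ to the start of its window. Applying Lemma~\ref{lem:volume} to the same trees, we see that $B(v,r)$ meets at most $C\Lambda_0^5$ windows of $L_k$. We may assume this at the radius $r'=C\Lambda_0^{16}r$ as well.

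For (iii), say that two vertices of $L_k$ are \emph{linked} if their indices differ by at most $\Lambda_0^{10}r^2$, or if they are joined by a path of at most $r$ edges outside $\HH_k$. Let $U'$ be the set reached from $v$ by at most $\Lambda_0^6$ links. It is $\cF_k$-measurable. Successive visits to $L_k$ of a path of length at most $r$ from $v$ are linked, and so are any two vertices of one window. Erasing returns to the same window, we obtain $B(v,r)\cap L_k\subset U'$. Conversely, linked vertices are at distance at most $C\Lambda_0^{10}r$, so $U'\subset B(v,r')$. Hence $U'$ is covered by $C\Lambda_0^{38}\le\Lambda$ intervals of length $r^2$. Let $U(v,r)$ be such a cover of $U'$ if one exists, and the empty set otherwise.
\end{proof}

We record a consequence for finite maps. W.o.p.\ there are $r$-deep trees on both sides of $v$, just outside the range in (ii), and no edge at the relevant levels passes over them. Decreasing $\eps$ in the lemma, we obtain:
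\begin{equation}\label{eq:local}
\parbox{0.85\textwidth}{There is an event of overwhelming probability, depending only on the $\Lambda r^2$ trees nearest to $v\in L_k$, on which the ball of radius $r$ about $v$ in $\HH_k$ lies in these trees and is determined by them.}
\end{equation}
Thus this ball can be coupled with the corresponding ball below $L_k$ in a finite map, whenever $Z_k\ge\Lambda r^2$.

\subsection{Envelopes}

Put $K=2b/a$ and $m(y)=\Lambda^2y^2$. A \emph{$y$-break} of a path $\pi$ is an interval $[l,l+y]$, with $l$ a multiple of $y$, such that $\omega(\pi[l,l+y])>2by$. If this interval is not a break, then $\pi[l,l+y]$ has at most $Ky$ edges. By Lemma~\ref{lem:short}(ii), it then stays in the trees at index distance less than $m(y)$ from $v_l$.

Fix $u\in L_{l_0}$ and levels $l_0<l_1<\cdots$, and put $m_j=m(l_{j+1}-l_j)$. Define
\[
i_0^-=i_0^+=u,\qquad i_{j+1}^{\pm}=\gamma_{i_j^{\pm}\pm2m_j}(l_{j+1}).
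\]
The $4m_j$ vertices of $L_{l_j}$ in $[i_j^--2m_j,i_j^-)\cup[i_j^+,i_j^++2m_j)$ are the \emph{immigrants} of stage $j$. The interval $[i_j^-,i_j^+)$ consists of the descendants of earlier immigrants, and $\gamma_u(l_j)\in[i_j^-,i_j^+]$. The immigrants' trees are independent copies of $\tau$. We call their union the \emph{envelope} of $u$. When all steps equal $y$ we call it the $y$-envelope.

A path is \emph{caught} at stage $j$ if $v_{l_j}$ is within index distance $m_j$ of $[i_j^-,i_j^+]$. If the next step is not a break, then $\pi[l_j,l_{j+1}]$ lies in the envelope and $v_{l_{j+1}}\in[i_{j+1}^-,i_{j+1}^+)$. So the path remains caught until it has a break. Finally, by \eqref{eq:merge}, all of $[i_j^-,i_j^+]$ is $2r$-pinned to $\gamma_u$ unless an earlier immigrant has a descendant on $L_{l_j+r}$. The probability of this is at most
\begin{equation}\label{eq:env}
\sum_{j'<j}4m_{j'}\,p_{l_j-l_{j'}+r}.
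\end{equation}
For the $y$-envelope, \eqref{eq:env} is at most $C\Lambda^2y/r$, uniformly in $j$.

\section{Concentration}\label{sec:conc}

In this section we prove the following proposition.

\begin{prop}\label{prop:conc}
For every $\eps>0$, w.o.p.\ in $h$ we have $|T_h-ch|\le h^{1/2+\eps}$.
\end{prop}

The proof is an induction on the following hypothesis. Let $h,N$ be powers of two with $h\ge N^2$, let $\chi\in(1/2,1]$ and $c_0\in[a,b]$, and put
\[
\Delta=h/N,\qquad f(k)=\Delta\,\max(k/h,1/N)^\chi .
\]
The hypothesis is
\begin{equation}\tag{H}\label{H}
\bP\{|T_k-c_0k|>f(k)\}\le q\qquad\text{for all }k\le h.
\end{equation}
Under \eqref{H}, we call an event \emph{likely} if it fails with probability at most $N^Cq+O(N^{-A})$ for every $A$, where $C$ is an absolute constant. We may assume that $N^Cq$ is small.

\subsection{Efficient paths}

Fix $k\le h$. A path in $\HH_j\cap B(o,Nh)$ from $L_j$ to $L_k$ is \emph{efficient} if its weight is at most $c_0(k-j)+(3b+1)\Delta$. We take $j$ to be a multiple of the first of the following scales:
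\[
y_1=C_1\Delta,\qquad y_2=\Delta N^{-1/3},\qquad t_*=\Delta N^{1/6},\qquad Y=\Delta N^{-1/6}.
\]
Here $C_1$ is a constant with $bC_1>3b+5$.

\begin{lem}\label{lem:eff}
Assume \eqref{H}. There is a likely event on which the following hold.
\begin{enumerate}
\item[(i)] If $l<l'\le h$ are multiples of $y_2$, or $l'=k$, then $T_{l'-l}(v)\ge c_0(l'-l)-2f(l'-l)$ for all $v\in L_l\cap B(o,Nh)$.
\item[(ii)] Every efficient path has no $y_1$-break, and has at most $CN^{2/3}$ $y_2$-breaks.
\item[(iii)] Let $l_0<l-t_*$ and $l$ be multiples of $y_1$, and let $u\in L_{l_0}$. Suppose that an efficient path is caught by the $y_1$-envelope of $u$ before level $l-t_*$, and has no $y_2$-break in $[l-t_*,l]$. If an event $\cP(u,l)$ occurs, then $v_l$ is $Y$-pinned to $\gamma_u$.
\end{enumerate}
The event $\cP(u,l)$ belongs to $\cF_{l+Y}$, and $\bP\{\cP(u,l)^c\mid\cF_{l_0}\}\le C\Lambda^2N^{-1/6}$.
\end{lem}

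\begin{proof}
We include in the event the conclusions of Lemma~\ref{lem:short}, for multiples of $y_2$ and for the finitely many radii used in this section.

Put $r=\max(1,h/N^3)$, and consider the vertices of $L_l$ whose index is a multiple of $r^2$. The expected number of these within index distance $r^2$ of the descendants of $\{\tau_i:|i|\le N^5h^2\}$ is polynomial in $N$. So \eqref{H} and a union bound control $T_{l'-l}$ at all of them. If $r=1$ this proves (i). Otherwise, by Lemma~\ref{lem:short}(i), moving to such a vertex costs at most $b\Lambda r\le h/N^2\le f(l'-l)$.

Suppose that an efficient path has $n_0$ $y$-breaks, where $y\in\{y_1,y_2\}$. Let $k_0,\dots,k_{n_0}$ be the lengths of the intervals between them. By (i) and \eqref{eq:last},
\[
n_0by\le(3b+1)\Delta+2\sum_if(k_i).
\]
Applied to a single $y_1$-break, with $f\le\Delta$, this argument contradicts the choice of $C_1$. For $y=y_2$ we use $f(k)\le\Delta(\sqrt{k/h}+N^{-1/2})$, which gives
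\[
n_0by_2\le C\Delta\sqrt{n_0+1}+2(n_0+1)\Delta N^{-1/2}.
\]
This proves (ii).

For (iii), form the envelope of $u$ with steps $y_1$ down to level $l-t_*$, and with steps $y_2$ from there to level $l$. The path remains caught in it. Let $\cP(u,l)$ be the event that no immigrant above $L_l$ has a descendant on $L_{l+Y/2}$. By \eqref{eq:env}, it fails with probability at most $C\Lambda^2(y_1/t_*+y_2/Y)$.
\end{proof}

\subsection{Improving the error}

\begin{prop}\label{prop:improve}
Assume \eqref{H}, and put $\beta=(\chi-1/2)/300$. There is $c_1\in[a,b]$ such that, for each $k\le h$, the event $|T_k-c_1k|\le\Delta N^{-\beta}$ is likely.
\end{prop}

\begin{proof}
Put $M=N^{1/100}$, $M'=M^{\chi-1/2}$, $S=h/M'$ and $s=S/M$. We divide the levels into $M'$ \emph{rows} of height $S$. Let $c_1s$ be the mean of $T_s$ truncated to $[c_0s-f(s),c_0s+f(s)]$, so that $|c_1-c_0|s\le f(s)$. Put $E=\Lambda\sqrt M f(s)$. By \eqref{eq:sub} and Hoeffding's inequality, the event
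\begin{equation}\label{eq:upper}
T_k\le c_1k+CM'E
\end{equation}
is likely.

For the lower bound, let $\pi$ be an optimal path for $T_k$. We work on the likely event that $\pi$ is efficient and Lemma~\ref{lem:eff} applies. Consider one row. To lighten the notation we count levels from the top of this row.

\emph{Step 1: a sparse set of geodesics.} The path $\pi$ has at most $Kh$ edges. So by Lemma~\ref{lem:short}(iii), its last visit to the top line lies in $U(\gamma(0),2Kh)$. By Lemma~\ref{lem:short}(ii), it subsequently stays in the trees rooted in a set $I$ of at most $C\Lambda^2h^2$ vertices of that line. The set $I$ is determined by the preceding rows, and all probabilities in Steps 1--3 are conditional on these.

Put $x=s/\Lambda$. For $jy_1<s/2$, call a descendant $i\in L_{jy_1}$ of $I$ \emph{tall} if its tree, cut at $L_{(j+1)y_1}$, has a vertex $x$ levels above $i$. Stopping ancestral lines when they first rise by $x/2$ shows that a given vertex is tall with probability at most $(2y_1/x)p_{x/2}$. The expected number of tall vertices is therefore at most $C|I|s/x^3\le C\Lambda^5(h/s)^2$.

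An ancestral line descends $y_1$ levels before rising by $x$ with probability $x/(x+y_1)$. Hence the probability that some descendant of $I$ on $L_s$ has no tall ancestor is at most
\begin{equation}\label{eq:tall}
|I|\Big(\frac{x}{x+y_1}\Big)^{s/(2y_1)}p_{s/2}\le C\Lambda^2(h/s)^2e^{-\Lambda/4}.
\end{equation}
To each tall $i\in L_{jy_1}$ we associate some vertices of $L_{(j+1)y_1}$, called \emph{sources}. They are the two vertices $u$ where $\gamma_i$ and $\gamma_{i+1}$ meet this line, together with the left endpoints of the intervals forming $U(u,2Ky_1)$, for each of these $u$. The sources on a line $L_l$ are $\cF_l$-measurable. Their expected total number is at most $C\Lambda^6(MM')^2$.

\emph{Step 2: the path is caught.} Suppose that $v_s$ has a tall ancestor $i\in L_{jy_1}$. By Lemma~\ref{lem:lines}(ii), $\pi[jy_1,s]$ visits $\gamma_i\cup\gamma_{i+1}$. Say that it does so during $\pi[j'y_1,(j'+1)y_1]$, which has at most $Ky_1$ edges. Let $u$ be the source at which the visited geodesic meets $L_{(j+1)y_1}$.

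If $j'>j$, then $v_{j'y_1}$ is joined to $\gamma_u(j'y_1)$ in $\HH_{j'y_1}$ by at most $2Ky_1$ edges. By Lemma~\ref{lem:short}(ii), the path is caught by the $y_1$-envelope of $u$. If $j'=j$, then $v_{(j+1)y_1}\in B(u,2Ky_1)$, so this vertex lies in $U(u,2Ky_1)$ and is within index distance $m(y_1)$ of a source. In either case, $\pi$ is caught by the envelope of some source by level $s$.

\emph{Step 3: good rows.} Call the row \emph{good} if every descendant of $I$ on $L_s$ has a tall ancestor, and every source $u$ has the following two properties.
\begin{itemize}
\item The event $\cP(u,l)$ fails for at most $s/(4y_1)$ multiples $l$ of $y_1$ in $[2s,S-s]$.
\item For every multiple $\theta$ of $y_1$ in $[2s,3s)$,
\[
\sum_{j=0}^{M-5}T_s(\gamma_u(\theta+js))\ge c_1(M-4)s-E .
\]
\end{itemize}
This event is determined at the bottom of the row. For a given source, the first property fails with probability at most $C\Lambda^2MN^{-1/6}$, by Markov's inequality. The terms in the second are independent copies of $T_s$. By Hoeffding's inequality, it fails with probability at most $N(Mq+e^{-\Lambda^2/2})$. Sum over the sources, add \eqref{eq:tall}, and recall that $M,M'\le N^{1/100}$. We find that the row is bad with conditional probability at most $1/M'$. Consequently, w.o.p.\ at most $\Lambda$ rows are bad.

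\emph{Step 4: the weight of a row.} Suppose that the row is good, and let $u$ be a source catching $\pi$. At most $CN^{2/3}t_*/y_1\le CN^{5/6}$ multiples of $y_1$ lie within $t_*$ of a $y_2$-break. This is much smaller than the number $s/y_1$ of choices of $\theta$. By Lemma~\ref{lem:eff}(iii), for some $\theta$ all the vertices $v_{\theta+js}$, $0\le j\le M-5$, are $Y$-pinned to $\gamma_u$. Apply \eqref{eq:last} to these blocks, and Lemma~\ref{lem:eff}(i) to the two remaining pieces. Since $MY\le f(s)$, the weight of $\pi$ in the row is at least $c_1S-CE$.

When $k=S$, there is positive probability that all this applies to the first row and that $T_S\le c_0S+f(S)$. Hence $(c_1-c_0)S\le f(S)+CE$. By Lemma~\ref{lem:eff}(i), in a bad or incomplete row the weight of $\pi$ falls short of $c_1$ times the height by at most $C(f(S)+E)$. Summing over rows, the event
\[
T_k\ge c_1k-CM'E-C\Lambda(f(S)+E)
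\]
is likely. Finally, $f(S)=\Delta M'^{-\chi}$ and $M'E=\Lambda\Delta M'^{-\chi}$, while $C\Lambda^2M'^{-\chi}\le N^{-\beta}$. Together with \eqref{eq:upper}, this proves the proposition.
\end{proof}

\subsection{Improving the probability}

Proposition~\ref{prop:improve} loses a power of $N$ in probability. The next lemma recovers it at a larger scale.

\begin{lem}\label{lem:square}
Let $h\ge N^4$, $\delta\in[N^{-2},1]$ and $c_1\in[a,b]$. Suppose that $\bP\{|T_h-c_1h|>\delta h\}\le q$. Then for all $k\le N^{11}h$ and all $A$,
\[
\bP\{|T_k-c_1k|>2\delta k+3bh\}\le N^Cq^2+O(N^{-A}),
\]
with $C$ an absolute constant.
\end{lem}

\begin{proof}
Use \eqref{eq:sub} with blocks of length $h$. Except with probability $N^{22}q^2$, at most one block exceeds $(c_1+\delta)h$. This gives the upper bound.

For the lower bound, apply Lemma~\ref{lem:short} with $N^{11}h$ in place of $h$. The last visit $v_{jh}$ of an optimal path lies in $U(\gamma(jh),KN^{11}h)$. Choose vertices of this set with spacing $(h/N^3)^2$. There are at most $N^{30}$ of them, and they are $\cF_{jh}$-measurable. Call $j$ bad if $T_h<(c_1-\delta)h$ at one of them. This event belongs to $\cF_{(j+1)h}$, and has probability at most $N^{30}q$ given $\cF_{jh}$. So two bad values occur with probability at most $N^Cq^2$. If $j$ is not bad, then Lemma~\ref{lem:short}(i) gives $T_h(v_{jh})\ge(c_1-2\delta)h$. Now sum \eqref{eq:last} over $j$.
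\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
We first obtain some exponent smaller than $1$. Take $\chi=1$, so that $\beta=1/600$. Fix $A$ large, and then $N_0$ large. Since $T_k/k\to c$ in probability, \eqref{H} holds with $N=N_0$, $c_0=c$ and $q=N_0^{-A}$, for some large $h=h_0\ge N_0^4$.

Suppose that \eqref{H} holds with parameters $h_j,N_j,c_j$ and $q=N_j^{-A}$. Proposition~\ref{prop:improve} and Lemma~\ref{lem:square} give $c_{j+1}$ such that
\begin{equation}\label{eq:step}
\bP\big\{|T_k-c_{j+1}k|>2kN_j^{-1-\beta}+3bh_j\big\}\le N_j^{C-2A}\qquad(k\le N_j^{11}h_j).
\end{equation}
Put $h_{j+1}=N_j^5h_j$, and choose $N_{j+1}\in[N_j^{1+\beta/3},N_j^{1+\beta/2}]$. If $A\ge2C$, then \eqref{eq:step} implies \eqref{H} with parameters $h_{j+1},N_{j+1},c_{j+1}$ and $q=N_{j+1}^{-A}$. So \eqref{eq:step} holds for all $j$.

For $k\in[h_{j+1},h_{j+2}]$, it gives $\bP\{|T_k-c_{j+1}k|>k/N_j\}\le N_j^{-A}$. Taking expectations at the endpoints of these intervals yields $|c_{j+1}-c_{j+2}|\le C/N_j$, and hence $|c_{j+1}-c|\le C/N_j$. Since $\log N_j$ grows geometrically, there is an absolute constant $\kappa>0$ with $N_j\ge h_{j+2}^{2\kappa}$ for large $j$. As $A$ was arbitrary, w.o.p.\ $|T_k-ck|\le k^{1-\kappa}$.

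Let $\chi_*<1$ be the infimum of those $\chi>1/2$ for which w.o.p.\ $|T_k-ck|\le k^\chi$. Suppose that $\chi_*>1/2$, and take $\chi$ slightly larger than $\chi_*$. With $N$ the largest power of two below $h^{1-\chi}$, hypothesis \eqref{H} holds with $c_0=c$ and with $q$ smaller than any power of $1/h$. Proposition~\ref{prop:improve} gives $c_1=c_1(h)$ such that w.o.p.
\[
|T_k-c_1k|\le Ch^{\chi'}\quad(k\le h),\qquad\text{where }\chi'=\chi-(1-\chi)\beta .
\]
Taking expectations gives $|\bE T_h-2\bE T_{h/2}|\le Ch^{\chi'}$. Summing over larger powers of two, we obtain $|\bE T_h-ch|\le Ch^{\chi'}$. So $c_1$ may be replaced by $c$. But $\chi'<\chi_*$ when $\chi$ is close enough to $\chi_*$, which is a contradiction.
\end{proof}

\section{The central limit theorem in the half-plane}\label{sec:half}

Let $\pi_h$ be an optimal path for $T_h$, and let $\rho_h(r)$ be the expected proportion of levels $l\le h$ at which its last visit $v_l$ is not $r$-pinned.

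\begin{thm}\label{thm:half}
\begin{enumerate}
\item[(i)] For $1\le r\le h^{0.48}$, we have $\rho_h(r)\le Cr^{-1/20}$.
\item[(ii)] We have $0\le\bE T_h-ch\le Ch^{0.48}$.
\item[(iii)] The limit $\sigma^2=\lim\Var(T_h)/h$ exists and is finite, and $(T_h-ch)/\sqrt h\convd N(0,\sigma^2)$.
\item[(iv)] If $\nu$ is not a point mass, then $\sigma>0$.
\end{enumerate}
\end{thm}

From now on we use Lemma~\ref{lem:eff} with $c_0=c$, $\chi=0.55$ and $N$ the largest power of two below $h^{0.45}$, after rounding $h$ up to a power of two. Likely events then hold w.o.p.\ in $h$. As $h$ is polynomial in $N$, we may use all levels in Lemmas~\ref{lem:short} and~\ref{lem:eff}. We may also translate the grids to contain any given level, keeping the same $m_0$ for a first step which may be shorter. The lemma then reads as follows.
\begin{equation}\label{eq:pin}
\parbox{0.85\textwidth}{There are events $\cP(l)$, each failing with probability at most $h^{-0.07}$, such that w.o.p.\ the following holds for every efficient path which starts caught by the envelope of $o$. Outside $O(h^{0.3})$ intervals of $O(h^{0.625})$ levels each, $v_l$ is $h^{0.48}$-pinned whenever $\cP(l)$ occurs.}
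\end{equation}
For a path starting at a level $j>0$, we use \eqref{eq:pin} only for multiples $l$ of $y_1$. In particular,
\begin{equation}\label{eq:top}
\rho_h(h^{0.48})\le Ch^{-0.07}.
\end{equation}

\subsection{Pinning at finite distance}

\begin{proof}[Proof of Theorem~\ref{thm:half}(i)]
By Lemma~\ref{lem:eff} with $\chi=0.51$, w.o.p.\ the path $\pi_s$ has no break at a scale of order $s^{0.51}$. By \eqref{eq:env}, its endpoint is $s^{0.55}$-pinned except with probability $Cs^{-0.03}$. Hence, outside an event of probability $Cs^{-0.03}$, the vertices $\gamma(l)$ and $\gamma(l+s)$ are joined in $\HH_l$ by a path of weight at most $cs+(b+1)s^{0.55}$.

Suppose in addition that the vertices $v_l$ and $v_{l+s}$ of $\pi_h$ are $s^{0.55}$-pinned. By optimality, $\pi_h[l,l+s]$ has weight at most $cs+(3b+1)s^{0.55}$. It is thus an efficient path of $\HH_l$ at scale $s$, and by Lemma~\ref{lem:short}(ii) it starts caught. Apply \eqref{eq:pin} in $\HH_l$, and average over $l\le h-s$. For $s\le h^{0.9}$ we obtain
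\[
\rho_h(s^{0.48})\le2\rho_h(s^{0.55})+Cs^{-0.03}.
\]
Put $r_0=h^{0.48}$ and $r_{i+1}=r_i^{48/55}$. Then $\rho_h(r_{i+1})\le2\rho_h(r_i)+Cr_i^{-1/20}$. By \eqref{eq:top},
\[
\rho_h(r_{i+1})\le C\sum_{j\le i}2^{i-j}r_j^{-1/20}\le Cr_i^{-1/20}
\]
as long as $r_i\ge2$. The claim follows since $\rho_h$ is non-increasing.
\end{proof}

\subsection{Mean and variance}

\begin{proof}[Proof of Theorem~\ref{thm:half}(ii)]
Put $g(h)=\bE T_h-ch\ge0$. The quantity $T_k+T_{h-k}(\gamma(k))-T_h$ is at most $bh^{0.48}$ if $v_k$ is $h^{0.48}$-pinned. In any case it is w.o.p.\ at most $3h^{1/2+\eps}$. Take expectations, average over $k<h$, and use \eqref{eq:top}. With $G(h)=\sum_{k<h}g(k)$, this gives $2G(h)/h\le g(h)+Ch^{0.48}$. Since $G(h+1)=G(h)+g(h)$, we deduce that
\[
\frac{G(h)}{h(h+1)}\le\frac{G(h+1)}{(h+1)(h+2)}+Ch^{-1.52}.
\]
As $G(h)=o(h^2)$, summation gives $G(h)\le Ch^{1.48}$. Subadditivity of $g$ then gives $g(h)\le2G(h)/(h-1)\le Ch^{0.48}$.
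\end{proof}

The next lemma is the form in which the central limit theorem will be used. Let $s$ be a power of two of order $h^{0.99}$. Let $\theta$ be an independent uniform multiple of $y_1$ in $[0,s)$, and put
\[
l_i=\theta+is,\qquad\xi_i=T_s(\gamma(l_i)).
\]
The $\xi_i$ are independent copies of $T_s$.

\begin{lem}\label{lem:blocks}
Let $\pi$ be a random path, chosen independently of $\theta$. Except with probability $O(h^{-0.05})$, if $\pi$ is efficient and starts caught by the envelope of $o$, then it is $h^{0.48}$-pinned at every level $l_i$ in its range. Moreover, summing over the blocks contained in $[0,h]$,
\begin{equation}\label{eq:blocks}
\bE\sum_i\big|\omega(\pi_h[l_i,l_{i+1}])-\xi_i\big|\le Ch^{0.496}.
\end{equation}
\end{lem}

\begin{proof}
In \eqref{eq:pin}, some $l_i$ falls in an exceptional interval with probability $O(h^{0.925}/s)$. Some $\cP(l_i)$ fails with probability $O(h^{-0.06})$. This proves the first claim.

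By Proposition~\ref{prop:conc} and a union bound over starting vertices, w.o.p.\ every piece $\pi_h[l,l']$ with $l'-l\le s$ has weight at least $c(l'-l)-h^{0.496}$. Also w.o.p.\ $|\xi_i-cs|\le h^{0.496}$ for all $i$. Apply the first bound to the two incomplete blocks, and use Theorem~\ref{thm:half}(ii). We see that the sum in \eqref{eq:blocks}, without absolute values, has mean at most $Ch^{0.496}$. The negative part of each term is at most $bh^{0.48}$ when $v_{l_i}$ is pinned, and w.o.p.\ at most $2h^{0.496}$ otherwise. As there are $O(h^{0.01})$ terms, the negative parts have total mean $O(h^{0.49})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}(iii)]
Put $\sigma_h^2=\Var(T_h)/h$, so that $\sigma_h=O(h^\eps)$ by Proposition~\ref{prop:conc}. Let $s'\in[h^{0.99},h^{0.995}]$, and use \eqref{eq:sub} with blocks of length $s'$ and one shorter block. The difference $\Gamma\ge0$ between the two sides has mean $O(h^{0.49})$ by (ii), and is w.o.p.\ at most $h^{0.506}$. So $\bE\Gamma^2=O(h^{0.996})$. Comparing standard deviations gives $|\sigma_h-\sigma_{s'}|\le Ch^{-0.002}$.

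If $h\le h'\le h^{1.005}$, the value $s'=h^{0.995}$ is allowed for both $h$ and $h'$. Thus $|\sigma_h-\sigma_{h'}|\le Ch^{-0.002}$, and it follows that $\sigma_h$ converges.

The $\xi_i$ now have mean $cs+O(s^{0.48})$ and variance $(\sigma^2+o(1))s$. They lie within $h^{0.496}$ of $cs$ w.o.p., and are bounded by $bs$. So Lindeberg's condition holds. The partial sums of $\xi_i-cs$, with space divided by $\sqrt h$ and levels divided by $h$, converge to $\sigma$ times a Brownian motion.

By \eqref{eq:blocks} it remains to treat the two incomplete blocks of $\pi_h$. Their excess weights over $c$ per level are w.o.p.\ at least $-h^{0.496}$. The sum of these two excesses has mean $O(h^{0.496})$, by (ii) and \eqref{eq:blocks}. Hence they are $o(\sqrt h)$.
\end{proof}

\subsection{Positivity of the variance}

\begin{proof}[Proof of Theorem~\ref{thm:half}(iv)]
We first show that $c>a$. Suppose that $c=a$, and put $\eta=(b-a)/2$. Then the expected number of edges of $\pi_h$ which ascend, or have weight above $a+\eta$, is $o(h)$. Fix $r$ and $L$, and call $l$ \emph{clean} if $\pi_h[l-L,l+1]$ has no such edge. By (i) and Lemma~\ref{lem:short}(ii), the expected proportion of levels $l$ which are clean and satisfy $|v_{l-L}|\le r^3$ is at least $1-Cr^{-1/20}-o(1)$.

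A descending edge from a vertex $i$ of a line ends on the next line, between $\gamma_i$ and $\gamma_{i+1}$. So descending paths from $[-r^3,r^3]\subset L_{l-L}$ stay in an interval containing $0$. Its length evolves as a branching process with $2r^3$ initial individuals and one immigrant per generation. For $L$ large in terms of $r$, the initial individuals leave no descendant on $L_l$ with probability at least $3/4$. Immigrants older than $t$ generations leave one with probability at most $\sum_{j>t}p_j$, and the others leave $t$ on average. Hence there is an absolute constant $R$ such that, with probability at least $1/2$, all these paths meet $L_l$ in $[-R,R]$.

This event belongs to $\cF_l$. Independently, with a probability $\kappa>0$ not depending on $r$ or $L$, all corners of the vertices $-R,\dots,R$ of $L_l$ have weight above $a+\eta$. When both events occur, $l$ cannot be clean with $|v_{l-L}|\le r^3$. Thus $\kappa/2\le Cr^{-1/20}$ for every $r$, which is absurd.

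Now put $\eta=(c-a)/4$. By (i), choose $r$ such that $\rho_h(r)\le1/10$ for large $h$. Choose $L$ with $\eta L\ge3br$ and $\bP\{T_L<(c-\eta)L\}\le1/10$. Let $G_l$ be the event that $v_l$ and $v_{l+L}$ are $r$-pinned and that $T_L(\gamma(l))\ge(c-\eta)L$. For large $h$, the average of $\bP\{G_l\}$ over $l\le h-L$ is at least $1/2$.

Let $I_l$ be the indicator that the $L$ edges of $\gamma$ between levels $l$ and $l+L$ all have weight at most $a+\eta$. Its mean is a constant $\kappa'>0$. Conditioning on $I_l=1$ can be realised by lowering these weights, and this never increases $T_h$. On $G_l$ we may then replace $\pi_h[l,l+L]$ by a detour along $\gamma$. This saves at least
\[
(c-\eta)L-(a+\eta)L-3br\ge\eta L .
\]
Hence $\mathbf{Cov}(T_h,I_l)\le-\kappa'\eta L\,\bP\{G_l\}$. The $I_l$ are independent as $l$ runs through a residue class modulo $L$. Bessel's inequality, for the best residue class, gives
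\[
\Var(T_h)\ge\sum_l\mathbf{Cov}(T_h,I_l)^2\ge h/C .\qedhere
\]
\end{proof}

\section{Finite quadrangulations}\label{sec:finite}

Let $x$ be the root of the labelled tree, and $\gamma$ the path of successors from its root corner. Write $D_n=d(x,v_*)$, $\lambda=\lambda_n$ and $X=X_n$. A tree has size $n$ with probability of order $n^{-3/2}$. So events holding w.o.p.\ in $n$ under $\bP$ also hold w.o.p.\ under $\bP_n$.

\subsection{The uniform bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Take $N=n$. By re-rooting and a union bound over the $O(n^2)$ pairs, it suffices to treat the pair $(x,v_*)$. Under $\bP$, define $k_0=0$ and
\[
r_j=\max\big(1,\lfloor\sqrt{Z_{k_j}}/\Lambda\rfloor\big),\qquad k_{j+1}=k_j+r_j,
\]
until the first index $J$ with $Z_{k_J}=0$. We need only consider $j,Z_{k_j}\le n+1$.

If $r_j\ge2$, we apply \eqref{eq:local} with radius $Kr_j$, together with Proposition~\ref{prop:conc}. W.o.p.\ the line $L_{k_{j+1}}$ is non-empty, and
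\[
|T_{r_j}(v)-cr_j|\le\Lambda\sqrt{r_j}\qquad\text{for all }v\in L_{k_j}.
\]
(For $r_j\le(\Lambda/b)^2$ the inequality is trivial, and otherwise $r_j$ is at least a power of $n$.) The same inequality is trivial when $r_j=1$. Thus $k_J=D_n$. Concatenating optimal paths, and using \eqref{eq:last} for the opposite bound, we obtain
\[
|X(x)|\le\Lambda\sum_{j<J}\sqrt{r_j}\le\Lambda\sqrt{JD_n}.
\]

If $r_j\in[r,2r)$, then $Z_{k_j}\le4\Lambda^2r^2$. By \eqref{eq:p}, with conditional probability at least $1/2$ the line $L_{k_j+4\Lambda r}$ is empty. At most $4\Lambda+1$ steps of length at least $r$ start before this line. Hence w.o.p.\ at most $5\Lambda^2$ steps have $r_j\in[r,2r)$. Summing over dyadic $r$ gives $J\le C\Lambda^2\log n$. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Decoupling the envelope}

We now work under $\bP_n$. Let $h$ be a power of two of order $\lambda\log n$. Let $\Delta$, $y=y_1$, $m=m(y)$ and $s$ be the corresponding scales of Section~\ref{sec:half}. Fix $\delta>0$ and $t\in(2\delta,\infty]$, and put $k_j=\delta\lambda+jy$. Let $R=R_n$ be such that $R/\lambda^2\to0$ sufficiently slowly.

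If $Z_{k_0}\ge3R$, we \emph{reserve} the first $R$ and the last $R$ vertices of $L_{k_0}$, and proceed as follows for $j=1,2,\dots$. Call a vertex of $L_{k_j}$ free if it does not descend from a vertex already reserved or selected. If $k_j>\min(t\lambda,h)$, or if there are fewer than $5m$ free vertices, stop and put $J=j$. Otherwise, \emph{select} the first $2m$ and the last $2m$ free vertices. If $Z_{k_0}<3R$, we do nothing.

Let $\fp$ be the tree in which the subtrees of the reserved and selected vertices are reduced to their roots. We call these subtrees \emph{deleted}. List the selected trees stage by stage, and complete the list with independent copies of $\tau$ to a list $\Theta$ of $4mh/y\le h^{1.56}$ trees.

\begin{lem}\label{lem:decouple}
The law of $(\fp,\Theta)$ is within $o(1)$, in total variation, of a law under which $\Theta$ is a list of independent copies of $\tau$, independent of $\fp$. Moreover, with high probability the following hold on the event $\{D_n\ge4\delta\lambda\}$.
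\begin{enumerate}
\item[(i)] We have $Z_{k_0}/R\to\infty$. The deleted trees have total size $o(n)$, and the labels vary by $o(\lambda)$ on each. They lie within distance $o(\lambda)$ of the part of $\gamma$ between levels $k_0$ and $k_J$.
\item[(ii)] Either $k_J>t\lambda$, or $|D_n-k_J|\le h^{0.9}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q_j(k)$ be the probability that $j$ independent trees have total size $k$. The procedure only inspects $\fp$. So under $\bP$, the deleted trees are independent given $\fp$. On $\{Z_{k_0}\ge3R\}$, the law of $(\fp,\Theta)$ under $\bP_n$ therefore has density
\[
q_{2R}(n-|\fp|-\Sigma)\big/q_1(n)
\]
with respect to its law under $\bP$, where $\Sigma$ is the total size of the selected trees.

First let $R/\lambda^2$ be constant. We have $q_1(n)\asymp\lambda^{-6}$, $\bP\{Z_{k_0}>0\}=O(\lambda^{-2})$ and $q_{2R}=O(\lambda^{-4})$. So the density relative to $\bP\{\cdot\mid Z_{k_0}>0\}$ is bounded. The trees of $\Theta$ have total size $o(R^2)$. By \eqref{eq:llt}, dropping $\Sigma$ changes the density by $o(1)$ in $L^1$. This proves the first claim.

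By \eqref{eq:p}, with high probability the labels vary by at most $h^{0.8}$ on each selected tree. If fewer than $5m$ free vertices remain at stage $J$, then under $\bP$ one of their trees is $(h^{0.9}/2)$-deep with probability $O(mh^{-1.8})=o(1)$. This event depends only on $\fp$, so the bound on the density transfers it to $\bP_n$. By a diagonal argument, these statements remain true if $R/\lambda^2\to0$ slowly enough.

The rescaled label processes in \eqref{eq:sphere} are asymptotically equicontinuous. So on $\{D_n\ge4\delta\lambda\}$, the trees rooted on $L_{k_0}$ have total size at least $\kappa n$, except with a probability which is small with $\kappa$. By \eqref{eq:q},
\[
\bP_n\{0<Z_{k_0}\le\eta\lambda^2,\ \text{this size is at least }\kappa n\}\le Cp_{k_0}\eta\lambda^2\kappa^{-3/2}\le C\eta\delta^{-2}\kappa^{-3/2}.
\]
Hence $\lambda^2/Z_{k_0}$ is tight on $\{D_n\ge4\delta\lambda\}$, and $Z_{k_0}/R\to\infty$.

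Given $\cF_{k_0}$, the trees rooted on $L_{k_0}$ are exchangeable. So the reserved trees have total size $o(n)$. By equicontinuity, for each $\eta>0$ the number of trees on $L_{k_0}$ whose labels vary by more than $\eta\lambda$ is tight. With high probability none of them is reserved. Finally, on its line, a reserved or selected vertex is separated from $\gamma$ only by parts of deleted trees. So \eqref{eq:merge} gives the remaining claim in (i). Part (ii) follows, since $D_n<h$ with high probability.
\end{proof}

Up to an event of vanishing probability, we may now construct a half-plane $\HH$, with top line at level $k_1$, whose $y$-envelope of $o$ has $\Theta$ as its list of immigrants. Given $\Theta$, we sample $\HH$ and $\theta$ independently of everything else. Put $l_i=k_1+\theta+is$, and let $\xi_i$ be the variables of Lemma~\ref{lem:blocks} in $\HH$.

Let $k'$ be the first $k_j$ exceeding $2\delta\lambda$. With high probability, no reserved tree reaches level $k'$. Then, for $k'\le k_j<k_J$, the parts of the deleted trees rooted on $L_{k_j}$ form the same ordered forest as the envelope in $\HH$. Let $i_0$ be the first index with $l_i\ge k'$.

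\subsection{One geodesic}

Let $\pi$ be any $d_\omega$-geodesic from $x$ to $v_*$, chosen as a function of the weighted tree.

\begin{prop}\label{prop:one}
On the event $\{D_n\ge4\delta\lambda\}$, with high probability $d(v_{l_{i_0}},\gamma(l_{i_0}))\le h^{0.48}$, and
\begin{equation}\label{eq:one}
X(\gamma(l_{i_0}))-X(w)=\sum_{i_0\le j<i}(\xi_j-cs)+o(\sqrt\lambda).
\end{equation}
The error is uniform over $i\ge i_0$ with $l_{i+1}<k_J$, and over vertices $w$ which lie on $\pi[l_i,l_{i+1}]$ or on $\gamma$ between levels $l_i$ and $l_{i+1}$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:main}(ii), w.o.p.
\begin{equation}\label{eq:tame}
\omega(\pi[l,l'])\le c(l'-l)+\Delta\qquad\text{for all }l<l'.
\end{equation}
The same theorem gives $d(x,w)+d(w,v_*)=D_n+o(\lambda)$, uniformly over $w\in\pi$. Geodesics between typical points of the Brownian sphere are unique (Theorem~\ref{thm:geo}). So there is a sequence $r=o(\lambda)$, with $r\ge\Delta$, such that with high probability $d(v_l,\gamma(l))\le r/2$ for all $l$.

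It follows that $v_{k_0}$ is joined to $\gamma(k_0)$ below $L_{k_0}$ by $O(r)$ edges: follow $\pi$ to $v_{k_0+r}$, cross to $\gamma$, and climb $\gamma$. We apply \eqref{eq:local} at $\gamma(k_0)$, with $N=\lambda/r$ and $\eps=1/2$. The event in \eqref{eq:local} depends on $o(\lambda^2)$ trees of $L_{k_0}$. Suppose that $Z_{k_0}\ge\eta\lambda^2$, and sum over the total size of the other trees. By \eqref{eq:q}, the failure probability under $\bP_n$ is at most a constant, depending on $\delta$ and $\eta$, times that under $\bP\{\cdot\mid Z_{k_0}>0\}$. So $v_{k_0}$ is at index distance $o(\lambda^2)$ from $\gamma(k_0)$. Since $R/\lambda^2\to0$ slowly, this distance is at most $R/2$ with high probability.

By \eqref{eq:tame}, each $\pi[k_j,k_{j+1}]$ has at most $Ky$ edges. By \eqref{eq:local}, for $j<J$ it stays in the trees at index distance less than $m$ from $v_{k_j}$. By induction on $j$, it stays in the deleted trees. Hence $\pi[k',k_J]$ is also a path of $\HH$, where it is efficient and caught.

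Let $\pi'$ be an optimal path for $T_h$ in $\HH$. It too stays in the envelope, so $\pi'[k',k_J]$ is a path of $Q_n$. By Lemma~\ref{lem:blocks}, with high probability both paths are $h^{0.48}$-pinned at every $l_i\in[k',k_J)$. The connecting paths lie in the envelope, by Lemma~\ref{lem:short}(ii), and so belong to $Q_n$ as well.

Pinning gives $\omega(\pi[l_i,l_{i+1}])\ge\xi_i-bh^{0.48}$ for each block. Since $\pi$ is a geodesic of $Q_n$, its total weight over these blocks exceeds that of $\pi'$ by at most $4bh^{0.48}$. Together with \eqref{eq:blocks}, this yields
\[
\sum_i\big|\omega(\pi[l_i,l_{i+1}])-\xi_i\big|=o(\sqrt\lambda).
\]
Thus \eqref{eq:one} holds for $w=v_{l_i}$, and by pinning also for $w=\gamma(l_i)$.

Now let $w$ precede $w'$, on $\gamma$ or on $\pi$. The triangle inequality gives
\[
X(w)-X(w')\le d_\omega(w,w')-c\,d(w,w')
\]
in the case of $\gamma$, and the reverse inequality in the case of $\pi$. Within one block, the right-hand side is $o(\sqrt\lambda)$ by Theorem~\ref{thm:main}(ii), and so is $\xi_i-cs$. Comparing $w$ with both ends of its block completes the proof.
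\end{proof}

Take $t=\infty$. By Lemma~\ref{lem:decouple}(ii) and Theorem~\ref{thm:main}(ii), $X=o(\sqrt\lambda)$ on the parts of $\gamma$ and $\pi$ beyond the last block. Also, $k_J$ is a function of $\fp$, and so is asymptotically independent of the $\xi_i$. As $\delta$ is arbitrary, the invariance principle for the $\xi_i$ has two consequences. First, for each $t_0>0$, the processes $\lambda^{-1/2}X(\gamma(\lambda t'\wedge D_n))$, $t'\ge t_0$, are tight with continuous limits. Second, for every $\eta>0$,
\begin{equation}\label{eq:end}
\lim_{\delta'\to0}\limsup_{n\to\infty}\bP_n\Big\{\exists\,w\in\pi:\ d(w,v_*)\le\delta'\lambda,\ |X(w)|>\eta\sqrt\lambda\Big\}=0 .
\end{equation}
We use symmetry to control the other end of the geodesic.

\begin{lem}\label{lem:start}
For every $\eta>0$,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\bP_n\big\{|X(x)-X(\gamma(l_{i_0}))|>\eta\sqrt\lambda\big\}=0 .
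\]
\end{lem}

\begin{proof}
The choice of $\pi$ was arbitrary. So \eqref{eq:end} holds with a union over all geodesics, and it is then a statement about the weighted map with two marked vertices.

Compare the law of $(Q_n,x,v_*)$ with the law in which the two vertices are uniform and distinct. The density of the former is $(n+1)/(2n)$ times the tree degree of $x$. It is bounded below, and it is tight under $\bP_n$. The two laws are therefore mutually contiguous. The second law is symmetric, so \eqref{eq:end} also holds with $x$ and $v_*$ exchanged.

Apply this to $w=v_{l_{i_0}}$. By Proposition~\ref{prop:one}, $d(x,w)=l_{i_0}+O(h^{0.48})\le3\delta\lambda$. Hence
\[
X(x)-X(\gamma(l_{i_0}))=d_\omega(x,w)-c\,d(x,w)+O(h^{0.48}),
\]
and the lemma follows.
\end{proof}

\subsection{Random finite-dimensional distributions}

\begin{proof}[Proof of Theorem~\ref{thm:snake}]
Let $\gamma^i$ be the path of successors from the corner at time $U_i$, parametrised from its starting vertex $x^i$. Let $\lambda\zeta_i$ be the number of its steps before it meets $\gamma^1\cup\dots\cup\gamma^{i-1}\cup\{v_*\}$. Put
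\[
W_i(t)=\lambda^{-1/2}\big(X(x^i)-X(\gamma^i(\lambda(t\wedge\zeta_i)))\big).
\]
Two successor paths merge one label below the larger of the minimal labels on the two contour arcs between their corners. So $\zeta_i$ converges jointly with \eqref{eq:sphere}, and its limit is positive by Theorem~\ref{thm:geo}.

We claim that $W_1,\dots,W_k$ converge jointly with \eqref{eq:sphere}, uniformly on $[t_0,\infty)$ for each $t_0>0$. The limits are $\sigma B_i(\cdot\wedge\zeta_i)$, where the $B_i$ are Brownian motions, independent of each other and of $(\be,\br,(U_i))$. The claim implies the theorem. Indeed, $\lambda^{-1/2}X(x^i)$ is the sum of the increments of the $W_j$ over the pieces forming $\gamma^i$, and the length shared by $\gamma^i$ and $\gamma^j$ converges on rescaling to $\br^*(U_i,U_j)$.

We argue by induction on $k$. Re-root the tree at the $k$-th sampled corner, and keep the other sampled corners and the original root as marks. These are independent uniform corners. Carry out the construction above with a finite value of $t$. The marks lie in $\fp$ with high probability, and are then uniform in $\fp$. So we may regard them as part of $\fp$ in Lemma~\ref{lem:decouple}.

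Let $\mathcal W$ consist of the processes in \eqref{eq:sphere}, the $U_i$, and $W_1,\dots,W_{k-1}$. Sample a second weighted tree, conditionally independent of the first given $\fp$ and with the same conditional law. Denote its map and its data by $Q_n'$ and $\mathcal W'$. We show that $\mathcal W$ and $\mathcal W'$ differ by $o(1)$ on the event $\{\zeta_k>t+2\delta\}$.

By Lemma~\ref{lem:decouple}(i), the two trees have asymptotically the same coding functions. Since $\mathbf d$ is a function of $(\be,\br)$, they also have asymptotically the same rescaled distances. On our event, the deleted trees do not reach the maximal level. So the two maps have the same $v_*$, and the same distances from $\fp$ to $v_*$. A corner of $\fp$ has the same successor in both maps, unless one of the two successors lies in a deleted tree. Thus the weighted maps agree outside an $o(\lambda)$-neighbourhood of the first $t\lambda$ steps of $\gamma^k$.

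For $i<k$, consider the $d_\omega$-geodesics from vertices of $\gamma^i$ to $v_*$, in either map. By Theorems~\ref{thm:main}(ii) and~\ref{thm:geo}, they stay within $o(\lambda)$ of $\gamma^i$, and so avoid this neighbourhood. They therefore belong to both maps. Hence with high probability $X$ takes the same values on $\gamma^i$ in both, as required.

Given $\fp$, the data $\mathcal W'$ are independent of the $\xi_i$. By Lemma~\ref{lem:decouple}, the $\xi_i$ are asymptotically independent of $\fp$. Proposition~\ref{prop:one} now shows that, on $\{\zeta_k>t+2\delta\}$, the increments of $W_k$ on $[2\delta,t]$ converge to those of $\sigma B_k$, independently of $\mathcal W$. Partition according to the value of $\zeta_k$, in intervals of length $\delta$, and let $\delta\to0$. The increment over the initial interval is negligible by Lemma~\ref{lem:start}. The increment over the final interval is negligible by the tightness noted before \eqref{eq:end}. This proves the claim.
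\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $k=1$ in Theorem~\ref{thm:snake}. Since $d(x_n(U_1),v_*)/\lambda_n\to\br^*(U_1,U_1)>0$, we obtain (i) for the pair $(x_n(U_1),v_*)$. The tree edge following a uniform corner is uniform, so its endpoint further from the root is a uniform non-root vertex. This vertex is within distance $2$ of $x_n(U_1)$ in $Q_n$, so the result holds for two uniform vertices. The assertion about $\sigma$ is Theorem~\ref{thm:half}(iv).
\end{proof}

\appendix
\section{Standard results and remaining proofs}

\subsection{Standard results}

By Kemperman's formula \cite[Chapter 6]{Pit}, the probability that $j$ independent copies of $\tau$ have total size $k$ is
\[
q_j(k)=\frac{j}{2k+j}\binom{2k+j}{k}2^{-2k-j}.
\]
Stirling's formula gives
\begin{equation}\label{eq:q}
q_1(k)\asymp k^{-3/2},\qquad q_j(k)\le C\min(j^{-2},jk^{-3/2}).
\end{equation}
It also gives a bounded, uniformly continuous function $\phi$ on $\mathbb R$ such that
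\begin{equation}\label{eq:llt}
\sup_{k\in\mathbb Z}\big|j^2q_j(k)-\phi(k/j^2)\big|\to0\qquad(j\to\infty).
\end{equation}

\begin{thm}[\cite{LG10,Mie09}]\label{thm:geo}
Let $U,U'$ be independent uniform variables on $[0,1]$. Almost surely, in the Brownian sphere there is a unique geodesic from the point coded by $U$ to the point where $\br$ is minimal, and its length is $\br^*(U,U)$. The geodesics from $U$ and $U'$ share a final segment of length $\br^*(U,U')$, which is strictly shorter than either of them. They are otherwise disjoint.
\end{thm}

\subsection{The volume of balls}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
We first bound the ball about $v_*$ in the map $Q$ coded by $\tau$. Give the root label $x\ge1$, and let $V$ be the number of vertices with label at most $2r$. Put $z=1+1/(144r^4)$, and let $F_x$ be the expectation of $z^V$ on the event that all labels are positive. Write $\bar F_x=(F_{x-1}+F_x+F_{x+1})/3$. Decomposing at the root, $F$ is the increasing limit of the iterates, started from $0$, of
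\[
F_x=\frac{z^{\mathbf 1\{x\le2r\}}}{2-\bar F_x}\quad(x\ge1),\qquad F_0=0 .
\]
For $z=1$ the solution is $1-p_x$, so $(1-p_x)(1+\bar p_x)=1$. Hence $G_x=1-p_x/2$ satisfies
\[
G_x(2-\bar G_x)=1+p_x\bar p_x/4\ge z^{\mathbf 1\{x\le2r\}},
\]
because $\bar p_x\ge p_x\ge1/(6r^2)$ for $x\le2r$. Since $G_0\ge0$, it follows that $F_x\le G_x\le1$. So the expectation of $z^V-1$, on the event that all labels are positive, is at most $p_x$.

If the maximal level of $\tau$ lies in $[jr,(j+1)r)$, add $(j+1)r$ to all labels. They become positive, and the vertices of $\tau$ in $B(v_*,r)$ are counted by $V$. Markov's inequality and a sum over $j$ give
\[
\bP\{|B(v_*,r)|\ge\Lambda r^4\}\le Cr^{-2}e^{-\Lambda/300}.
\]
Let $\mathcal B$ be the event that $Q$ contains a set of diameter at most $r$ with at least $\Lambda r^4$ vertices. Given $Q$, the vertex $v_*$ is uniform. Therefore, for every $n$,
\begin{equation}\label{eq:bad}
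\bP\{\mathcal B\}\le C\,\frac{n}{r^6}\,e^{-\Lambda/300}+\bP\{\text{size}>n\}.
\end{equation}

We now embed $W$ trees in $Q$. Put $k=\lceil10\sqrt W\rceil$. By the branching property,
\[
p_k/4\le p_{2k}\le\bE\min(1,p_kZ_k)\le\bP\{Z_k\ge W\}+Wp_k^2 .
\]
Since $Wp_k\le1/50$, we obtain $\bP\{Z_k\ge W\}\ge1/(CW)$. On this event, the first $W$ trees rooted on $L_k$ are independent copies of $\tau$. The graph which they would span in $\HH$ is a subgraph of $Q$. So the probability that the conclusion of the lemma fails is at most $CW\,\bP\{\mathcal B\}$. Take $n=W^2N^{2A}$ in \eqref{eq:bad}, and use \eqref{eq:q} and $W\le N^Cr^2$. The failure probability is $O(N^{-A})$, uniformly in $r$.
\end{proof}

\end{document}
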